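# Exponential mixing for frame flows and for non-integrable smooth Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a transitive compact group extension of a smooth Anosov flow is exponentially mixing unless it has a flat factor. No bunching, contact or dimension assumption is made. Consequently, in dimensions other than 4 and 8, every ergodic frame flow of a closed negatively curved manifold is exponentially mixing. In all dimensions, the frame flow of a strictly quarter-pinched manifold is exponentially mixing. For the trivial group, we find that a transitive smooth Anosov flow is exponentially mixing if and only if $E^s\oplus E^u$ is not integrable.

## 1. Introduction

Let $\varphi_t$ be a $C^\infty$ Anosov flow on a closed connected manifold $\mathcal M$. Let $G$ be a compact connected Lie group, possibly trivial, and $P\to\mathcal M$ a principal $G$-bundle. Let $\Phi_t$ be a $C^\infty$ flow on $P$ that covers $\varphi_t$ and commutes with $G$. The group $L=\mathbb R\times G$ acts on $P$ by $p\cdot(t,g)=\Phi_t(p)g$. There is an invariant splitting
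$$TP=E^s\oplus\mathfrak l\oplus E^u,$$
where $\mathfrak l$ is the Lie algebra of $L$.

We say that $\Phi$ has a **flat factor** if $E^s\oplus\mathfrak i\oplus E^u$ is $C^1$ and integrable for some ideal $\mathfrak i\ne\mathfrak l$. We say that $\Phi$ is **exponentially mixing** for a measure $m$ if for every $\beta\in(0,1]$ there are $C,\gamma>0$ such that
$$\Big|\int (f_1\circ\Phi_t)f_2\,dm-\int f_1\,dm\int f_2\,dm\Big|\le Ce^{-\gamma t}\|f_1\|_{C^\beta}\|f_2\|_{C^\beta}\qquad(t\ge0).$$

**Theorem A.** *Suppose that $\Phi$ is topologically transitive and has no flat factor. Let $\mu$ be the equilibrium state of a Hölder potential on $\mathcal M$. Then $\Phi$ is exponentially mixing for the $G$-invariant lift of $\mu$.*

**Theorem B.** *Let $M$ be a closed connected oriented smooth Riemannian manifold of dimension $n\ge3$ with negative sectional curvature. Equip its frame bundles with their smooth invariant measures.*

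1. *If $n\ne4,8$, the frame flow is exponentially mixing if and only if it is ergodic. In particular, it is exponentially mixing whenever $n\ne7$ is odd.*
2. *If $M$ is strictly $1/4$-pinched, the frame flow is exponentially mixing.*
3. *If $M$ is Kähler, the unitary frame flow is exponentially mixing if and only if it is ergodic. In particular, it is exponentially mixing when the complex dimension is odd or equal to $2$.*

**Theorem C.** *A transitive $C^\infty$ Anosov flow is exponentially mixing for one, equivalently every, Hölder equilibrium state if and only if $E^s\oplus E^u$ is not a $C^1$ integrable distribution. In particular, it is exponentially mixing if its strong foliations are not jointly integrable.*

### Previous results

Brin and Gromov [BG] proved ergodicity of the frame flow in odd dimensions other than 7. They also proved ergodicity of the unitary frame flow in the dimensions listed in (3). Cekić, Lefeuvre, Moroianu and Semmelmann [CLMS] treated the remaining real frame flows under pinching. Zhang and Zhang [ZZ] recently reached Brin's conjectured constant $1/4$. We use [BG] and [ZZ] only to supply ergodicity in Theorem B.

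For locally symmetric manifolds, exponential mixing follows from representation theory [Mo]. In variable curvature, the best general rate was faster than any polynomial, due to Cekić–Lefeuvre [CL] and Pollicott–Zhang [PZ], following Dolgopyat [D2]. Siddiqi [Si] obtained exponential mixing under additional regularity and accessibility hypotheses.

For Anosov flows, the Bowen–Ruelle conjecture predicts that mixing implies exponential mixing. The main known cases are:

- $C^1$ strong foliations that are not jointly integrable (Dolgopyat [D1]);
- contact flows (Liverani [Li], and Stoyanov [St] for Gibbs measures);
- SRB measures of non-integrable flows with a $C^{1+}$ stable bundle (Butterley–War [BW]);
- $C^\infty$ flows in dimension three (Tsujii–Zhang [TZ]).

Theorem C extends the last result to all dimensions. It proves the Bowen–Ruelle conjecture for $C^\infty$ flows without a global cross-section, and for all $C^\infty$ flows when $b_1(\mathcal M)\le1$. In general it reduces the smooth conjecture to Plante's conjecture [Pl] that a jointly integrable Anosov flow is not mixing. We do not prove Plante's conjecture. Nor do we prove Brin's conjecture that full holonomy implies ergodicity, or remove the pinching assumption in dimensions 4 and 8.

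### Method

The holonomy $K$ around stable–unstable quadrilaterals is only Hölder. We first show that it cannot be flat to infinite order anywhere (§3), using a one-scale version of Journé's interpolation argument [J].

We then approximate $K$, to any prescribed exponential accuracy, by one finite-dimensional space of functions (§4). This uses higher-order versions of the templates of Tsujii–Zhang [TZ]; see also [EPZ]. The main new point is that this space behaves regularly at almost all scales, without any assumption on Lyapunov exponents.

This gives non-concentration of $K$ (§5) and a flattening estimate (§6). Combining these two kinds of estimate is a strategy of Khalil [Kh] and Baker–Khalil–Sahlsten [BKS]. Our flattening proof joins Erdős–Kahane counting with majorants in the style of Dolgopyat and Dyatlov–Jin [DJ]. For large representations of the semisimple part of $G$ we use the Bourgain–Gamburd method [BdS, HdS].

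## 2. Preliminaries

Constants $c,C,\gamma>0$ may change from line to line. Sections 3–7 assume the hypotheses of Theorem A.

**Charts.** Fix an Ad-invariant inner product on $\mathfrak l$ and a $G$-invariant adapted metric on $P$. The bundles $E^s,E^u$ and their foliations $W^s,W^u$ are Hölder and $L$-invariant. The leaves are smooth and vary continuously in the $C^\infty$ topology. Let $\omega$ be the continuous $\mathfrak l$-valued one-form with kernel $E^s\oplus E^u$ that is the identity on $\mathfrak l$. It is $\Phi$-invariant and Ad-equivariant.

A *chart at $p$* is a coordinate map
$$\kappa(x,y,z)=\kappa(x,y,0)\cdot\exp z,\qquad (x,y,z)\in\mathbb R^{d_u}\times\mathbb R^{d_s}\times\mathfrak l,$$
whose $x$- and $y$-axes are normal coordinates on $W^u(p)$ and $W^s(p)$. Fix a $C^\infty$-compact family of charts containing one at every point. Let $B$ be a small closed ball about $0$ in the $x$-space, well inside the domains of all charts. Let $L_0$ be a small neighbourhood of the identity in $L$.

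**Coding.** Take a Markov section of very small size, with mixing subshift $(\Sigma,\sigma)$, whose rectangles are unions of strong stable pieces [Bo, Ra]. Write a sequence with zeroth symbol $i$ as $(s,u)\in\Sigma_i^-\times\Sigma_i^+$, its past and future. Lift one unstable piece of each rectangle to $P$, and then the stable pieces through it. This gives Hölder maps $X:\Sigma\to P$ and $\mathbf c=(\mathbf r,\mathbf g):\Sigma^+\to L$, with $\mathbf r>0$, such that
$$X(s,u)\cdot\mathbf c(u)=X(\sigma(s,u)).$$
Each *stable plaque* $X(\Sigma_i^-,u)$ lies in one strong stable leaf.

Fix $\bar u\in\Sigma_i^+$. Define the Hölder function $K$, with values close to the identity of $L$, by
$$Y(s,u):=X(s,u)\cdot K(s,u)\in W^u_{\rm loc}(X(s,\bar u)).$$
The sets $Y(s,\Sigma_i^+)$ are the *unstable plaques*. Every plaque is the closure of its interior in its leaf. We choose the section so small that plaques are much smaller than $B$, and all products of values of $K^{\pm1}$ used below lie in $L_0$.

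We write $u|n=u_0\dots u_n$ and call this a word of length $n$. The cylinder of a word $w$ is $[w]$. If $|w|=n$, the Markov property says that $Y(s,[w])$ is an $L$-translate of a full plaque, by a negative time comparable to $n$. It therefore has diameter $O(e^{-cn})$ and contains a leafwise ball of radius $ce^{-Cn}$. The same holds for pasts. Since product coordinates are bi-Hölder,
$$X([w^-]\times[w^+])\cdot L_0\ \text{ contains a ball of radius }ce^{-Cn}\quad\text{if }|w^\pm|=n.\tag{2.1}$$

Let $s^nu$ denote $u$ with the preceding $n$ symbols of $s$ prefixed, and put $\mathbf c_n=\mathbf c\cdot(\mathbf c\circ\sigma)\cdots(\mathbf c\circ\sigma^{n-1})$. Backward contraction of unstable leaves gives
$$d\big(\mathbf c_n(s^nu)^{-1},\ K(s,u)\,\mathbf c_n(s^n\bar u)^{-1}\big)\le Ce^{-cn}.\tag{2.2}$$

The measure $\mu$ is the suspension of a Gibbs measure $\nu$. On $\Sigma_i^-\times\Sigma_i^+$, it has a positive Hölder density with respect to the product of its normalized marginals $\nu^-$ and $\nu^+$. Write $\nu_w$ for $\nu^+$ conditioned on $[w]$. Every admissible one-symbol extension has conditional probability at least $c$, and $\sigma^{|w|}_*\nu_w\le C\nu^+$.

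We usually fix the symbol $i$. A property depending on $n$ holds **with high probability** if it holds outside a set of futures of measure $O(e^{-\gamma n})$, for some $\gamma>0$.

## 3. The holonomy is nowhere flat

A *test family* is a compact set of unitary representations of $\mathfrak l$ on a fixed $\mathbb C^m$, none of which annihilates a nonzero vector. We write $d\rho$ for such a representation and $\rho$ for its exponential on $L_0$.

**Proposition 3.1.** *For every test family there is $A$ with the following property for all large $n$. Let $\rho$ belong to the family and $|w^\pm|=n$. For arbitrary functions $\psi_\pm:[w^\pm]\to\mathbb C^m$ with $|\psi_-|=1$,*
$$\sup_{[w^-]\times[w^+]}|\rho(K(s,u))\psi_-(s)-\psi_+(u)|\ge e^{-An}.$$

*Proof.* Suppose not. Put the values of $\psi_+$ on stable plaques and those of $\psi_-$ on unstable plaques. Extend them by the rule $\psi(p\cdot l)=\rho(l)^{-1}\psi(p)$. By (2.1), we obtain a sequence of balls $B(p,C\delta)$, with $\delta\to0$, carrying equivariant functions $\psi^s,\psi^u$. They are constant on local stable and unstable leaves respectively, and
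$$|\psi^u|=1,\qquad \psi^s-\psi^u=O(\delta^M)\ \text{ for every }M.$$

**Step 1: smoothing.** We show that for every $M$ there is a smooth equivariant $\psi$ on $B(p,c\delta)$ with
$$|\psi|=1+o(1),\qquad \|\psi\|_{C^k}=O(\delta^{-k}),\qquad d\psi+d\rho(\omega)\psi=O(\delta^M).\tag{3.1}$$

Work on the transversal $z=0$ of a chart at $p$, rescaled by $\delta^{-1}$. The traces of the leaves $W^u\cdot L_0$ are graphs $y=b+g_b(x)$ with $g_b(0)=0$. Let $\theta\le1$ be a Hölder exponent of the splitting, and set $\eta=\delta^{\theta/3}$. Fix a large $N$. For functions on $[-2,2]^{d_u}$ put
$$\|f\|_*=\max_{k\le N}\eta^{-k}\|D^kf\|_\infty .$$
This is an algebra norm up to a constant. We have $Dg_b=O(\delta^\theta)$, and $D^kg_b=O(\delta^{k-1})$ for $k\ge2$. Thus $\|g_b\|_*=O(\eta)$. Also $\|\psi^u(\cdot,b+g_b)\|_*=O(1)$. The same statements hold for stable traces.

Choose product grids $\Gamma\subset[-1,1]^{d_u}$ and $\Gamma'\subset[-1,1]^{d_s}$, with $N$ values of each coordinate. On any small perturbation $\tilde\Gamma$ of $\Gamma$, interpolation $I$ by polynomials of degree less than $N$ in each variable is uniformly well posed. Subtracting a Taylor polynomial gives $\|f-If\|_{C^N}\le C\|D^Nf\|_\infty$. Hence
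$$\|If\|_*\le C\|f\|_*,\qquad \|f\|_{C^N}\le C\big(\max_{\tilde\Gamma}|f|+\|D^Nf\|_\infty\big).\tag{3.2}$$

Intersect the stable traces through $\Gamma\times0$ with the unstable traces through $0\times\Gamma'$. The result is a small perturbation of $\Gamma\times\Gamma'$. Let $\Pi(x,y)$ interpolate $\psi^u$ on it, and put $S=\max_{b\in\Gamma'}\|\Pi(\cdot,b)\|_*$. As a polynomial in $y$, $\Pi$ has coefficients of $*$-norm $O(S)$. Therefore, for all bounded $b$,
$$\|\Pi(\cdot,b+g_b)-\Pi(\cdot,b)\|_*\le C\eta S.$$
For $b\in\Gamma'$, the polynomial $\Pi(\cdot,b)$ interpolates $\psi^u(\cdot,b+g_b)$ minus this difference. So $S\le C+C\eta S$, and $S=O(1)$. Thus $\Pi$ has $N$th derivatives $O(\eta^N)$ along every unstable trace. The same holds along stable traces, because $\psi^s-\psi^u=O(\eta^N)$.

The second inequality in (3.2) now gives $\Pi-\psi^u=O(\eta^N)$ on both families of grid traces. Every trace meeting the unit cube crosses the opposite family in a perturbed grid. Applying (3.2) again, $\Pi-\psi^u$ and $\Pi-\psi^s$ are $O(\eta^N)$ in $C^1$ along all such unstable and stable traces respectively. Undo the rescaling and extend $\Pi$ equivariantly. For large $N$ this gives (3.1).

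**Step 2: the rough part of $\omega$.** For $\ell\in\mathfrak l^*$ put $\omega_\ell=\ell\circ\omega$. Let $W(q)$ be the stable disc of a fixed small radius about $q$. For a section $\beta$ of $T^*P$ over $W(q)$, let $\|\beta\|_{r,q}$ be its $C^{r-1,1}$ norm.

The coefficient of $D^r\beta$ in $D^r(\Phi_t^*\beta)$ is $O(e^{(C-cr)t})$, with $C,c$ independent of $r$. Fix a large $r\ge4$ and then a large $t_0$. Interpolating the lower derivatives gives
$$\|\Phi_{t_0}^*\beta\|_{r,q}\le\tfrac12\|\beta\|_{r,\Phi_{t_0}q}+C\|\beta\|_\infty.\tag{3.3}$$

Let $\mathcal S^s$ be the Ad-invariant space of those $\ell$ with $\sup_q\|\omega_\ell\|_{r,q}<\infty$. Every stable disc contains a point with dense backward orbit, since such points form a dense set saturated by $L$ and $W^u$. Iterating (3.3) along such an orbit and taking limits shows that
$$\|\omega_\ell\|_{r,q}<\infty\text{ for one }q\quad\Longrightarrow\quad \ell\in\mathcal S^s.\tag{3.4}$$

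*Claim.* Given $a$, there is $M_a$ such that the following is impossible for small $\delta$: a unit covector $\ell\perp\mathcal S^s$ and a section $\beta$ over a stable disc of radius $c\delta$ satisfy $\|\beta\|_{C^{r-1,1}}\le\delta^{-a}$ and $|\beta-\omega_\ell|\le\delta^{M_a}$.

To see this, cut $\beta$ off outside the disc of half the radius and pull it back for time $t=C_a\log(1/\delta)$. Choose $M_a$ so that $e^{Ct}\delta^{M_a}\to0$. Since $\omega_\ell$ is invariant, all intermediate pullbacks are uniformly bounded. If $C_a$ is large, (3.3) shows that the final pullback has bounded $C^{r-1,1}$ norm on a full disc $W(q)$, on which the cutoff equals one. There it is $\omega_\ell+o(1)$. A subsequential limit contradicts (3.4). This proves the claim.

For $q\in B(p,c\delta/2)$ and a unit vector $v$, put
$$\ell_{q,v}=\operatorname{Re}\langle d\rho(\cdot)\psi(q),v\rangle.$$
By (3.1), $\psi=\psi(q)+O(\delta^M)$ on the stable disc about $q$ of radius comparable to $\delta$. On that disc,
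$$\omega_{\ell_{q,v}}=-d\operatorname{Re}\langle\psi,v\rangle+O(\delta^M).$$
Subtract the component of $\ell_{q,v}$ in $\mathcal S^s$, normalize, and apply the claim. For any prescribed $M'$, taking $M$ large gives $\operatorname{dist}(\ell_{q,v},\mathcal S^s)\le\delta^{M'}$. The same holds for the analogous space $\mathcal S^u$.

Let $\mathfrak i$ be the ideal annihilated by $\mathcal S^s\cap\mathcal S^u$, and $\mathfrak j$ its orthogonal ideal. We have proved
$$d\rho(Z)\psi=O(\delta^{M'}|Z|)\qquad(Z\in\mathfrak i).\tag{3.5}$$

**Step 3: the smooth part.** The component $\omega^{\mathfrak j}$ is uniformly $C^{r-1,1}$ along stable leaves and, by equivariance, along the leaves $W^u\cdot L_0$. Journé's theorem [J] says that uniform $C^{k,\alpha}$ regularity along two transverse foliations with uniformly smooth leaves implies $C^{k,\alpha}$ regularity, for $0<\alpha<1$. Thus $\omega^{\mathfrak j}$ is $C^2$. Let
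$$\Omega=d\omega^{\mathfrak j}+\tfrac12[\omega^{\mathfrak j},\omega^{\mathfrak j}].$$

The space $\{\ell\in\mathfrak j^*:\ell\circ\Omega=0\}$ is Ad-invariant. It is zero, since otherwise its annihilator would define a flat factor. By invariance and the existence of dense orbits, $\ell\circ\Omega$ cannot vanish on a stable disc when $\ell\ne0$. Compactness gives $\sup_{W(q)}|\ell\circ\Omega|\ge c|\ell|$. Applying the flow, the supremum on any stable disc of radius $c\delta$ is at least $c\delta^C|\ell|$.

On the other hand, $d\psi+d\rho(\omega^{\mathfrak j})\psi$ is $O(\delta^{M'})$ in $C^0$ and $O(\delta^{-3})$ in $C^2$. It is therefore $O(\delta^{(M'-3)/2})$ in $C^1$. Taking its covariant exterior derivative gives
$$d\rho(\Omega)\psi=O(\delta^{(M'-3)/2}).$$
For large $M'$, this forces $\ell_{p,v}|_{\mathfrak j}=o(1)$. Together with (3.5), it shows that $d\rho(Z)\psi(p)=o(|Z|)$ for all $Z\in\mathfrak l$. This contradicts the definition of a test family. ∎

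## 4. A finite-dimensional model

For a real function $v$ on $\Sigma_i^+$, write $|v|_w=\sup_{[w]}v-\inf_{[w]}v$. Given a space $V$ of such functions, call $w$ **$q$-good** if
$$|v|_{w'}\le |v|_w/100$$
for every $v\in V$ and every extension $w'$ of $w$ by $q$ symbols.

**Proposition 4.1.** *For every $A>0$ there is a finite-dimensional space $V\subset C(\Sigma_i^+,\mathbb R)$, containing the constants, such that every $|\cdot|_w$ is a norm on $V/\mathbb R$ and the following hold.*

**(V0)** *Let $F$ range over a bounded subset of $C^\infty(L_0,\mathbb R)$. For all $s,s'$ and every $w$ of length $n$, there is $v\in V$ with $\|v\|_\infty\le Ce^{Cn}$ and*
$$|F(K(s',u)^{-1}K(s,u))-v(u)|\le Ce^{-An}\qquad(u\in[w]).$$

**(V1)** *For every $\varepsilon>0$ there is $q$ such that, with high probability, $u|j$ is $q$-good for all but $\varepsilon n$ of the times $j<n$.*

**(V2)** *Put $\Lambda_j(u)=\log\operatorname{vol}\{v\in V/\mathbb R:|v|_{u|j}\le1\}$. For every $\varepsilon>0$ there is $\eta>0$ such that, with high probability,*
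$$\sum_{j\in J}(\Lambda_{j+1}-\Lambda_j)\le\varepsilon n\quad\text{for all }J\subset[0,n)\text{ with }|J|\le\eta n.$$

By time reversal, the same holds for functions $s\mapsto F(K(s,u)K(s,u')^{-1})$ of the past.

### 4.1. Smooth functions under repeated contraction

Write $\|\Psi\|_r$ for the $C^r(B)$ norm and $[\Psi]_k$ for the norm of the $k$-jet at $0$.

Consider maps $g_j:B\to B$ fixing $0$, and matrix functions $A_j$ on $B$ with $\|A_j\|_\infty\le1$. Assume that $g_j,A_j,A_j^{-1}$ are bounded in every $C^r$, that $Dg_j(0)^{-1}$ is bounded, and that
$$\|D(g_j\circ\dots\circ g_{j+m-1})\|_\infty\le Ce^{-cm}.$$
For a vector function $\Psi$, set $\Psi_0=\Psi$ and $\Psi_{j+1}=A_j\cdot(\Psi_j\circ g_j)$.

The action on $k$-jets is block triangular, and the inverses of its diagonal blocks have norm at most $C^{k+1}$. Hence, with $C_0$ independent of $k\ge1$,
$$[\Psi_j]_k\le C_ke^{C_0km}[\Psi_{j+m}]_k.\tag{4.1}$$

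**Lemma 4.2.** *Let $\mathcal V$ be a finite-dimensional space of smooth vector functions. Assume that for some $k_0\ge1$ we have $\|\Psi\|_r\le C_r[\Psi]_{k_0}$ for all $r$ and $\Psi\in\mathcal V$. Given $\varepsilon>0$, there are $k_1$ and constants $Q_r$ with the following property. For every $n$ there is $k\in[k_0,k_1]$ such that all but $\varepsilon n/k$ of the times $j<n$ satisfy*
$$\|\Psi_j\|_r\le Q_r[\Psi_j]_k\qquad\text{for all }r\text{ and all }\Psi\in\mathcal V.\tag{4.2}$$
*The constants depend only on $\varepsilon$, the dimensions, and the bounds in the hypotheses.*

The factor $1/k$ is what will compensate for the factor $k$ in (4.1).

*Proof.* Every derivative of positive order of an $m$-fold composition of the $g_j$ is $O(e^{-cm})$. The corresponding matrix products are bounded in every $C^r$, because derivatives of their factors are summable. Subtracting a Taylor polynomial and applying the chain rule gives, for $k<r$,
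$$\|\Psi_{j+m}\|_r\le C_r\|\Psi_j\|_r,\qquad \|\Psi_{j+m}\|_r\le C_r\big(e^{-ckm}\|\Psi_j\|_r+[\Psi_j]_k\big).\tag{4.3}$$

Take $r=k_1+1$, with $k_1$ to be chosen. Put $Z_j=\log\operatorname{vol}\{\Psi\in\mathcal V:\|\Psi_j\|_r\le1\}$. By (4.1) with $k=k_0$, and by (4.3),
$$Z_j-Z_0\le C_1j+C_r',\qquad Z_{j+m}-Z_j\ge-C_r',$$
where $C_1$ does not depend on $r$. Moreover, if some $\Psi$ satisfies $[\Psi_j]_k<e^{-ckm}\|\Psi_j\|_r$, then (4.3) and convexity give
$$Z_{j+m}-Z_j\ge ckm-C_r'.$$

Choose $m\ge C_r'$ and suppose $n\ge m$. Put $I=\lceil n/m\rceil$ and $e_a=1+(Z_{(a+1)m}-Z_{am})/m\ge0$. Then $\sum_{a<I}e_a\le(C_1+2)I$, so
$$\sum_{k\ge1}\#\{a<I:e_a\ge ck\}\le(C_1+2)I/c.$$
The harmonic series diverges. We can therefore choose $k_1$ in advance so that, for some $k\in[k_0,k_1]$, at most $\varepsilon I/(4k)$ indices have $e_a\ge ck$.

For every other index, $\|\Psi_{am}\|_r\le e^{ckm}[\Psi_{am}]_k$ on $\mathcal V$. By (4.1) and (4.3), a bound of the same form holds throughout that block of $m$ times. This proves (4.2) for $r=k_1+1$, with at most $\varepsilon n/(2k)$ exceptions. When $n<m$, take $k=k_0$; there are then no exceptions.

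For each $r'>k_1+1$, apply what we have just proved with $\varepsilon2^{-r'}/k_1$ in place of $\varepsilon$, and with an upper index $k_1'\ge r'$. Outside the corresponding exceptional times, $\|\Psi_j\|_{k_1'+1}\le C\|\Psi_j\|_{k_1'}$. Interpolation then gives $\|\Psi_j\|_{r'}\le C'\|\Psi_j\|_0$. Taking the union of the exceptional sets finishes the proof. ∎

### 4.2. Construction of $V$

Fix integers $N$ and $d$, to be chosen in §4.3. In a chart $\kappa$, the stable leaf through $(x,0,0)$ is a graph
$$y\mapsto(x+a_x(y),\,y,\,b_x(y)),\qquad a_x(0)=0,\quad b_x(0)=0.$$
Give weight $k$ to the Taylor coefficients of order $k$ of $(a_x,b_x)$. The **template** $\Theta_\kappa(x)$ is the vector of all monomials of weight at most $N$ in these coefficients, including $1$. It takes values in a fixed space $E$ and is continuous in $(\kappa,x)$.

Suppose an element of $L$ carries part of the unstable axis of $\kappa'$ into that of $\kappa$, inducing a map $g$. Then
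$$\Theta_\kappa(g(x))=\mathsf M(x)\Theta_{\kappa'}(x)\tag{4.4}$$
for a smooth invertible matrix $\mathsf M$. Indeed, the coordinate change preserves $\{y=0\}$. Along a stable leaf, the order-$k$ coefficients of the new $y$ are therefore polynomials of weight at most $k-1$, with invertible linear part. The inverse series has the same property. The order-$k$ coefficients of the new graph thus have weight at most $k$. We take $\mathsf M$ to be the matrix of this substitution. These matrices respect composition, and for bounded elements of $L$ they and their inverses are bounded in every $C^r$.

We transport $E^*$-valued functions by $\phi\mapsto\mathsf M^{T}(\phi\circ g)$. This preserves the pairing $\langle\phi,\Theta\rangle$.

Let $k_*$ be the largest number of smooth, pointwise independent functions $\phi_1,\dots,\phi_{k_*}:O\to E^*$ that annihilate $\Theta_{\kappa_*}$. The maximum is over **all** charts $\kappa_*$ and **all** nonempty open sets $O\subset B$. Fix a maximizer and put
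$$\Xi=\phi_1\wedge\dots\wedge\phi_{k_*},$$
with $\Xi=1$ if $k_*=0$. For a polynomial $\phi:O\to E^*$ of degree at most $d$, set
$$v=\langle\phi,\Theta_{\kappa_*}\rangle,\qquad\Psi=\phi\wedge\Xi,\qquad\text{so that}\qquad\iota_\Theta\Psi=v\,\Xi.\tag{4.5}$$
Let $\mathcal V$ be the space of these $\Psi$.

After shrinking $O$, there is $k_0\geq1$ such that the $k_0$-jet at any point is injective on $\mathcal V$. To see this, pass to a connected open set on which the kernels of the first $\dim\mathcal V+2$ jet maps have constant rank. Two consecutive kernels coincide. Differentiating a section of this common kernel shows that it is a constant subspace. Its elements therefore vanish on the smaller set.

By the Markov property, there is a past $s_*\in\Sigma_i^-$ such that an element of $L$ carries the plaque $Y(s_*,\Sigma_i^+)$ into $\kappa_*(O)$. We can also require it to carry the closed leafwise neighbourhood of radius $\operatorname{diam}B$ into $\kappa_*(O)$. Transport (4.5) to this plaque, and let $V$ be the resulting space of functions $v$ on $\Sigma_i^+$.

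If $v$ vanishes on a cylinder, maximality of $k_*$ forces $\Psi$ to vanish on an open set. Hence $\Psi=0$ and $v=0$. Thus $V\cong\mathcal V$, and every $|\cdot|_w$ is a norm on $V/\mathbb R$.

For a future $u$, choose charts $\kappa_j$ at
$$p_j=\Phi_{\mathbf r(u)+\dots+\mathbf r(\sigma^{j-1}u)}Y(s_*,u).$$
Transport $\Psi$ and $\Xi$ to these charts, multiplying both by the same small constant at each step. Call the results $\Psi_j$ and $\Xi_j$. The last identity in (4.5) persists. Lemma 4.2 applies to both $\mathcal V$ and $\mathbb R\Xi$, uniformly in $u$.

### 4.3. Proof of (V0)

We may assume $n$ is large. Use the charts along some $u^0\in[w]$, and let $m=\lfloor\varepsilon_0n\rfloor$ for a small $\varepsilon_0$. Put
$$D_s(u)=K(s_*,u)^{-1}K(s,u),\qquad k_s(u)=D_s(u)D_s(u^0)^{-1}.$$
The points $Y(s,u)D_s(u^0)^{-1}$ lie on one unstable leaf, which meets the local stable leaf of $p_0$. They also lie on $W^s(Y(s_*,u))\cdot k_s(u)$.

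In the chart $\kappa_m$, the image of this unstable leaf is a graph $(x,\alpha(x),\vartheta(x))$. It is exponentially close to the unstable axis and bounded in every $C^r$. By interpolation, $\alpha=O(h)$ in every $C^r$, where $h=e^{-cm}$. If $x$ represents $u$, then $k_s(u)$ is determined by
$$x'=x+a_x(y),\qquad y=\alpha(x'),\qquad k_s(u)=\exp(-b_x(y))\exp\vartheta(x').$$

Replacing $a_x,b_x$ by their Taylor polynomials of order $N$ changes $k_s$ by $O(h^N)$. Substitute $y=h\hat y$. The implicit function theorem expresses the resulting solution as a uniformly smooth function of $x$ and the small variables $h^{|\beta|}\partial_y^\beta(a_x,b_x)(0)$. Do the same for $s'$, and Taylor expand in these variables. We get
$$F(K(s',u)^{-1}K(s,u))=\langle\phi(x),\Theta_{\kappa_m}(x)\rangle+O(h^N),$$
with $\phi$ bounded in every $C^r$.

Transport $\phi$ back to $\kappa_*$. On a ball of radius $ce^{-C_1m}$, its $C^r$ norm is $O(e^{(C_N+C_1r)m})$. Here $C_1$ depends only on the flow, and $C_N$ only on the flow and $N$. The cylinder $[w]$ has diameter $O(e^{-cn})$. Choose $\varepsilon_0$ with $C_1\varepsilon_0\le c/2$. The Taylor polynomial of degree $d$ then approximates the transported function on $[w]$ with error $O(e^{C_Nn-cdn/2})$, and its coefficients are $O(e^{Cn})$. Choose first $N$ and then $d$ so that both errors are $O(e^{-An})$. ∎

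### 4.4. Proof of (V1) and (V2)

In the chart $\kappa_j$, the cylinder $[u|j]$ becomes a full plaque, translated by a bounded element of $L$. It is parametrized by a map $e:\Sigma^+_{u_j}\to B/2$. The pairs $(\kappa_j,e)$ lie in a compact family of such *charted plaques*. Each charted plaque contains $0$ and is the closure of its interior. Consequently:

$(*)$ A smooth function with a nonzero jet at $0$ cannot vanish identically on a charted plaque.

**Step 1: finite-order zeros are null.** Let $f$ be a smooth vector function and $e$ a charted plaque. Let $Z$ be the set of $u$ such that $f$ vanishes at $e(u)$ to finite order. We claim that $\nu^+(Z)=0$.

For $u\in Z$, apply Lemma 4.2 to $\mathbb Rf$ along $u$, with $A_j=1$. At infinitely many times, the normalized $f_j$ lies in a fixed compact set of functions with nonzero $k_1$-jet at $0$. By $(*)$ and compactness, it is nowhere zero on some subcylinder of bounded relative depth. So $u$ is not a density point of $Z$ for cylinders. Martingale convergence proves the claim.

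A further compactness argument makes this uniform. Fix $k$, $c>0$, and a $C^\infty$-compact set of functions $f$. Uniformly in $f$ and $e$,
$$\nu^+\{u:|f(e(u))|\le\eta,\ |j^kf(e(u))|\ge c\}\longrightarrow0\quad\text{as }\eta\to0.\tag{4.6}$$

**Step 2: control of $\Xi$.** For every $\varepsilon>0$ there are constants $Q_r'$ such that, with high probability, all but $\varepsilon n$ of the times $j<n$ satisfy
$$\|\Xi_j\|_r\le Q_r'\min_B|\Xi_j|\qquad\text{for all }r.\tag{4.7}$$

Indeed, by Lemma 4.2, all but $\varepsilon n/4$ times satisfy $\|\Xi_j\|_r\le Q_r[\Xi_j]_{k_1}$ for all $r$. Let $\mathcal E_j$ be the set of futures for which this holds but $|\Xi_j(0)|\le\eta[\Xi_j]_{k_1}$.

Take two futures in $\mathcal E_j$ with the same word of length $j$. Their functions $\Xi_j$ differ by a uniformly smooth change of chart. Each of the two numbers $[\Xi_j]_{k_1}$ therefore bounds the other up to a constant. Apply (4.6) to one of these functions, normalized. For small $\eta$, uniform continuity shows that $\mathcal E_j$ lies in a union of cylinders of length $j+q_0$ whose conditional probability, given $u|j$, is at most $\varepsilon/8$. Here $q_0$ is independent of $j$.

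Chernoff's inequality on each residue class modulo $q_0$ shows that, with high probability, at most $\varepsilon n/4$ of these events occur. At each remaining time, $|\Xi_j|\ge\frac\eta2[\Xi_j]_{k_1}$ on a ball of fixed radius. A fixed number of steps later, (4.7) holds. This proves the assertion.

**Step 3: comparison of norms.** Call $j$ *regular* if (4.2) holds for $\mathcal V$ and (4.7) holds. At regular times,
$$\sup_{[u|j]}|v|\asymp\frac{[\Psi_j]_k}{|\Xi_j(0)|}\qquad(v\in V),\tag{4.8}$$
and the functions $v/\sup_{[u|j]}|v|$ are uniformly equicontinuous on their charted plaques. The constants depend only on $k_1,Q_r,Q_r'$.

The upper bound follows from (4.5). Equicontinuity follows from the same identity once the lower bound is known. Suppose the lower bound fails. Normalize $[\Psi_j]_k=1$ and pass to a limit. We obtain a smooth, pointwise decomposable $(k_*+1)$-covector $\Psi_\infty$, with a nonzero jet at $0$, such that $\iota_\Theta\Psi_\infty=0$ on a charted plaque. By $(*)$, it is nonzero on an open subset of that plaque. There its factors give $k_*+1$ independent smooth relations for the template. This contradicts maximality.

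**Step 4: conclusion.** Apply Step 3 to $v-v(u)$. Equicontinuity shows that regular times are $q$-good for a fixed $q$. This proves (V1).

For (V2), take $\varepsilon$ small. Apply Lemma 4.2 on $[0,2n)$, and Step 2 with $\varepsilon/k_1$. With high probability, at most $4\varepsilon n/k$ times are irregular. Enlarging the constants, time $0$ is regular. Since $|\Xi_j(0)|$ is nonincreasing, (4.1) and (4.8) give, for regular $j<j'$,
$$\Lambda_{j'}-\Lambda_j\le C_0(\dim V)k(j'-j)+C_\varepsilon.$$
A set $J\subset[0,n)$ is covered by at most $|J|$ intervals between consecutive regular times. Their total length is at most $|J|+4\varepsilon n/k$. As $\Lambda_j$ is nondecreasing,
$$\sum_{j\in J}(\Lambda_{j+1}-\Lambda_j)\le4C_0(\dim V)\varepsilon n+C_\varepsilon'|J|.$$
Choose first $\varepsilon$ and then $\eta$ small. This proves (V2) and Proposition 4.1. ∎

## 5. Non-concentration

**Proposition 5.1.** *For every test family there are $\alpha,C>0$ such that, for every $\rho$ in the family, every $t>0$, and all measurable $\psi_\pm$ with $|\psi_-|=1$,*
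$$(\nu^-\times\nu^+)\{|\rho(K(s,u))\psi_-(s)-\psi_+(u)|\le t\}\le Ct^\alpha.$$

*Proof.* We first prove a one-sided estimate. Let $g$ be the supremum of the moduli of any family of functions of the form in (V0). For fixed $A'$ and all $\lambda\ge e^{-A'n}$,
$$\nu^+\{u:g(u)<\lambda/4,\ \sup_{[u|n]}g\ge\lambda\}\le Ce^{-\gamma n}.\tag{5.1}$$

Choose $V$ so that, for large $n$, these functions are approximated within $\lambda/100$ on cylinders of length at least $n/2$. Choose $q$ by (V1) with $\varepsilon=1/4$. Suppose $w$ is $q$-good, $|w|\ge n/2$, and $\sup_{[w]}g\ge\lambda$. Some approximant $v$ has $\sup_{[w]}|v|\ge0.9\lambda$. On a $q$-symbol extension containing its maximum point, $|v|\ge0.98\sup_{[w]}|v|$. Hence $g\ge\lambda/2$ on that extension.

A future in (5.1) must avoid such an extension at each good time in $[n/2,n)$. The extension has conditional probability at least $c^q$. With high probability, successively choosing good times at least $q$ apart yields at least $n/(5q)$ of them. This proves (5.1). The same estimate holds for pasts.

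Now let the set in the proposition have measure $p$. By Cauchy–Schwarz, quadruples $(s_0,s,u_0,u)$ for which all four pairs belong to it have measure at least $p^4$. For these quadruples, with $v=\psi_-(s_0)$,
$$f(s,u):=\big|\rho(K(s,u)^{-1}K(s_0,u))v-\rho(K(s,u_0)^{-1}K(s_0,u_0))v\big|^2\le16t^2.$$

Fix $s_0,u_0$. As a function of $u$, $f$ has the form in (V0). Multiplying inside the norm by $\rho(K(s,u))$ shows that, as a function of $s$, it has the time-reversed form. By Proposition 3.1, its supremum on every product of cylinders of length $n$ is at least $\lambda=e^{-2An}$.

For each future word $w$ of length $n$, apply (5.1) in the past to $\sup_{u\in[w]}f(s,u)$. Outside a set of pairs of measure $Ce^{-\gamma n}$, we obtain $\sup_{[u|n]}f(s,\cdot)\ge\lambda/4$. Now apply (5.1) in the future. It follows that $f\ge\lambda/16$ outside a set of measure $Ce^{-\gamma n}$. For small $t$, choose the largest $n$ with $16t^2<\lambda/16$. Then $p^4\le Ce^{-\gamma n}$, as required. ∎

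## 6. Flattening

Let $V$ be given by Proposition 4.1. Put $m_w(v)=\int e^{iv}\,d\nu_w$.

**Proposition 6.1.** *Given $A,\varepsilon>0$, there is $\gamma>0$ such that the following holds for large $n$. For each word $w$ of length $n$, let $\theta_w$ be a probability measure on $\{v\in V:\|v\|_\infty\le e^{An}\}$. Suppose that it gives mass at most $\beta$ to every unit ball of $|\cdot|_w$. Then*
$$\sum_{|w|=n}\nu^+[w]\int|m_w(v)|^2\,d\theta_w(v)\le e^{-\gamma n}+e^{\varepsilon n}\beta.$$

*Proof.* By (V1), there is an integer $A'\ge4$ such that, with $n'=A'n$ and with high probability,
$$|v|_{u|j}\le e^{-An}\|v\|_\infty\qquad(j\ge n'/2).\tag{6.1}$$
Put $\varepsilon'=\varepsilon/(4A')$. Choose a small $\eta$ satisfying (V2) for $\varepsilon'$, and then $q$ satisfying (V1) for $\eta/4$. Call $u$ *typical* if it satisfies (6.1) and these two properties at length $n'$.

Define stopping times along every future. Let $j_1$ be the first time at least $n$ that is $q$-good or at least $n'$. If $j_k<n'$, let $j_{k+1}$ be the first such time at least $j_k+q$. A stopping word is *terminal* if its length is at least $n'$. For a nonterminal stopping word $w$, let $\mathbb E$ denote the $\nu_w$-average over the next stopping word $w'$.

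**Majorants.** Let $H_w(v)\le1$ be the least number $H$ such that $|m_w(v)|\le H$ and
$$|e^{-iv'(x)}m_w(v+v')-m_w(v)|\le2H|v'|_w\qquad(v'\in V,\ x\in[w]).$$
Suppose $w$ is nonterminal, and decompose the left side over $w'$. Moving $x$ into $[w']$ costs at most $|v'|_wH_{w'}$, and $|v'|_{w'}\le|v'|_w/100$. So the left side is at most $1.02\,|v'|_w\,\mathbb EH_{w'}$. Hence
$$H_w\le\max\{|m_w|,\ 0.51\,\mathbb EH_{w'}\}\le\mathbb EH_{w'}.\tag{6.2}$$

For a small $\delta>0$, say that $v$ is *aligned at $w$* if $H_w(v)^2>(1-\delta)\mathbb EH_{w'}(v)^2$. Let $b(v,u)$ count the nonterminal stopping words along $u$ at which $v$ is not aligned. Iterating (6.2) gives, for $|w|=n$,
$$|m_w(v)|^2\le\int(1-\delta)^{b(v,u)}\,d\nu_w(u).\tag{6.3}$$

**Separation.** We claim that if $v$ and $v+v'$ are both aligned at $w$, then
$$|v'|_w\le1\quad\Longrightarrow\quad|v'|_w\le t_0:=C_q\sqrt\delta.\tag{6.4}$$

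Alignment and (6.2) imply $H_w=|m_w|>0$ and
$$\mathbb E|m_{w'}-m_w|^2+\mathbb E(H_{w'}^2-|m_{w'}|^2)\le2\delta|m_w|^2.$$
Each $q$-symbol extension $\tilde w$ of $w$ has conditional probability at least $c^q$. Thus, for small $\delta$,
$$m_{\tilde w}=m_w\big(1+O_q(\sqrt\delta)\big),\qquad\mathbb E(H_{w'}\mid\tilde w)\le2|m_w|.$$
These estimates hold at both $v$ and $v+v'$. Put $t=|v'|_w\le1$. For $x\in[\tilde w]$, decomposing over $w'$ as before gives
$$|e^{-iv'(x)}m_{\tilde w}(v+v')-m_{\tilde w}(v)|\le3|v'|_{\tilde w}\,\mathbb E(H_{w'}(v)\mid\tilde w)\le0.06\,t\,|m_w(v)|.$$
It follows that, for every $x\in[w]$,
$$\big|e^{iv'(x)}-m_w(v+v')/m_w(v)\big|\le0.06\,t+O_q(\sqrt\delta).$$
Comparing a maximum and a minimum point of $v'$ gives $2\sin(t/2)\le0.12\,t+O_q(\sqrt\delta)$. This proves (6.4).

**Counting.** Fix a typical $u$. Let $j_1,\dots,j_m$ be its nonterminal stopping times, and put $j_0=n$. Then $j_m\ge n'/2$. Set $\Delta_k=\Lambda_{j_{k+1}}-\Lambda_{j_k}$ for $k<m$. By (V2), $\sum\Delta_k\le Cn'$. So there is a constant $\Delta$ such that at most $\eta n'/(4q)$ indices have $\Delta_k>\Delta$.

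Fix $S\subset\{1,\dots,m\}$ with $|S|\le\eta n'/(4q)$. Consider the functions $v$ with $\|v\|_\infty\le e^{An}$ that are aligned at $u|j_k$ for all $k\in\{1,\dots,m\}\setminus S$. Let $N_k$ be the least number of subsets of $|\cdot|_{u|j_k}$-diameter at most $t_0$ that cover them. By (6.1), $N_m\le C_\delta$. Comparing the volumes of nested convex bodies gives
$$N_k\le C_Ve^{\Delta_k}N_{k+1},\qquad|\cdot|_{u|j_k}\le C_Ve^{\Delta_k}|\cdot|_{u|j_{k+1}},$$
where $C_V$ depends only on $\dim V$.

Now choose $\delta$ so that $C_Ve^\Delta t_0\le1$. If $k\ge1$, $k\notin S$ and $\Delta_k\le\Delta$, then (6.4) gives the better bound $N_k\le N_{k+1}$. The intervals $[j_k,j_{k+1})$ for the other indices have total length at most $\eta n'$, since each contains at most $q$ good times. By (V2),
$$N_0\le C_\delta C_V^{\eta n'}e^{\varepsilon'n'}.$$

We may assume $\eta$ was chosen so that both $C_V^{\eta n'}$ and the number of sets $S$ are at most $e^{\varepsilon'n'}$. Therefore, for typical $u$,
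$$\theta_{u|n}\{v:b(v,u)\le\eta n'/(4q)\}\le C_\delta e^{3\varepsilon'n'}\beta.$$
Integrate (6.3) and use Fubini's theorem. Atypical futures, and pairs with larger $b(v,u)$, contribute $O(e^{-\gamma n})$. ∎

## 7. Proof of Theorem A

Near the identity, $L=\mathbb R^a\times G'$, where $G'$ is compact, semisimple and simply connected, or trivial. Write $K=(K^{\rm ab},K')$. An irreducible unitary representation of $L$ has the form $\rho=e^{i\xi}\otimes\pi$. Put $T=\|d\rho\|$ and $|\pi|=\|d\pi\|$.

### 7.1. The semisimple input

Below, $H$ ranges over proper closed connected subgroups of $G'$, and $H^{(r)}$ is its $r$-neighbourhood.

**Lemma 7.1.** *Given $\alpha>0$, there is $\varepsilon_1>0$ such that the following holds for large $|\pi|$. If a probability measure $\lambda$ on $G'$ satisfies $\lambda(xH^{(r)})\le|\pi|^{\varepsilon_1}r^\alpha$ for all $x,H,r$, then*
$$\Big\|\int f(g)\pi(g)\,d\lambda(g)\Big\|\le|\pi|^{-\varepsilon_1}\qquad\text{for all scalar }f\text{ with }|f|\le1.$$

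*Proof.* Write $\lambda_\delta$ for smoothing at scale $\delta$, and $N(\cdot,\delta)$ for covering numbers. We use the following flattening lemma. There is $\varepsilon>0$ such that, for small $\delta$, if a symmetric probability $\lambda$ satisfies
$$\lambda(xH^{(r)})\le\delta^{-\varepsilon}r^\alpha\quad(r\ge\delta),\qquad\|\lambda_\delta\|_2^2\ge\delta^{-1/2},$$
then $\|(\lambda*\lambda)_\delta\|_2\le\delta^\varepsilon\|\lambda_\delta\|_2$.

For simple $G'$ this is [BdS, Lemma 2.5]. That proof uses simplicity only in its final appeal to a product theorem. If the conclusion fails, it produces a set $S$, in a prescribed neighbourhood of the identity, such that
$$\lambda_\delta*\lambda_\delta(S)\ge\delta^{O(\varepsilon)},\quad N(S,\delta)\le\delta^{-\dim G'+1/2-O(\varepsilon)},\quad N(SSS,\delta)\le\delta^{-O(\varepsilon)}N(S,\delta).$$
By the first inequality, covering $S$ requires at least $\delta^{O(\varepsilon)}r^{-\alpha}$ sets $xH^{(r)}$.

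For semisimple $G'$ this contradicts [HdS, Theorem 1.2]. That theorem provides, for each $\alpha'>0$, an $\varepsilon'>0$ such that $N(SSS,\delta)\ge\delta^{-\varepsilon'}N(S,\delta)$ whenever:

- $N(S,\delta)\le\delta^{-\dim G'+\alpha'}$;
- the image of $S$ in each quotient by a normal $H$ has $r$-covering number at least $\delta^{\varepsilon'}r^{-\alpha'}$ for all $r\ge\delta$;
- $S$ lies in no $H^{(\delta^{\varepsilon'})}$.

Now take $\lambda$ as in the statement and $\delta=c/|\pi|$. The coset bound is preserved by convolution. After boundedly many flattening steps we obtain a bounded $k$ with $\|((\check\lambda*\lambda)^{*k})_\delta\|_2^2\le\delta^{-1/2}$. Let $U=\int f\pi\,d\lambda$. Then $(U^*U)^k$ is the Fourier coefficient at $\pi$ of a complex measure dominated by $(\check\lambda*\lambda)^{*k}$. Plancherel's formula gives $\dim\pi\cdot\|U\|^{4k}\le C\delta^{-1/2}$. Since $\dim\pi\ge c|\pi|$, the lemma follows. ∎

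### 7.2. Cancellation

**Proposition 7.2.** *There are $c,\gamma>0$ such that, for every $\rho$ with $T$ large, there is $n\ge c\log T$ with*
$$\sum_{|w|=n}\int_{[w]}\Big|\int\rho(K(s,u))h_w(s)\,d\nu^-(s)\Big|^2d\nu^+(u)\le T^{-\gamma}$$
*for all measurable vector functions $h_w$ with $|h_w|\le1$.*

*Proof.* Let $\alpha$ be given by Proposition 5.1 for the characters $e^{i\chi}$ with $|\chi|=1$. Choose $a_0\in(0,1)$ so small that words of length $n=\lfloor a_0\log T\rfloor$ have measure at least $T^{-\alpha/4}$. Then choose $a_1\in(0,1/2)$ so small that, if $|\pi|\le T^{a_1}$, the function $\pi(K'(s,\cdot))$ varies by $O(T^{-a_1})$ on each such cylinder.

**Case 1: $|\pi|\le T^{a_1}$.** Here $|\xi|\asymp T$. Up to an error $O(T^{-a_1})$, absorb $\pi(K')$ into $h_w$. After expanding the square, it suffices to bound, uniformly in $s'$,
$$\sum_w\nu^+[w]\int\Big|\int e^{i\xi(K^{\rm ab}(s,u)-K^{\rm ab}(s',u))}\,d\nu_w(u)\Big|\,d\nu^-(s).\tag{7.1}$$
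Apply Proposition 4.1 with $A=3/a_0$. On $[w]$, the phase is within $O(T^{-1})$ of some $v_{w,s}\in V$ with norm at most $e^{Cn}$. By continuity, we may choose $v_{w,s}$ locally constant in $s$. Let $\theta_w$ be its law.

Consider the pasts for which $v_{w,s}$ lies in a given unit ball of $|\cdot|_w$. Put $\chi=\xi/|\xi|$. For these pasts and all $u\in[w]$, the number $\chi(K^{\rm ab}(s,u))$ is within $O(T^{-1})$ of a function of $s$ plus a function of $u$. By Proposition 5.1, the ball has $\theta_w$-measure at most $CT^{-\alpha}/\nu^+[w]\le T^{-\alpha/2}$. Proposition 6.1, with $\varepsilon=\alpha/4$, and Cauchy–Schwarz bound (7.1) by $T^{-\gamma}$.

**Case 2: $|\pi|>T^{a_1}$.** Let $\rho_0$ be the complexification of the sum of $\mathfrak g'$ and the orthogonal complement of the invariants in $\operatorname{End}\mathfrak g'$. It has no nonzero fixed vector, but every $H$ fixes a unit vector. Indeed, if $\mathfrak h$ is an ideal, take a vector in its complement. Otherwise take the non-invariant part of the orthogonal projection onto $\mathfrak h$. Let $\alpha_0$ be the exponent in Proposition 5.1 for $\rho_0$, and let $\varepsilon_1$ be the corresponding constant in Lemma 7.1.

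Let $\mathcal T_w:L^2(\nu^-)\to L^2(\nu_w)$ have kernel $\rho(K(s,u))$. The kernel of $(\mathcal T_w^*\mathcal T_w)^2$ at $(s_0,s_1)$ is the average of
$$\rho\big(K(s_0,u)^{-1}K(s,u)K(s,u')^{-1}K(s_1,u')\big)$$
over independent $s\sim\nu^-$ and $u,u'\sim\nu_w$. Let $g$ be the $G'$-component of this product, and $\lambda$ its law.

If $g\in xH^{(r)}$ and $H$ fixes the unit vector $v$, then $|\rho_0(g)v-\rho_0(x)v|\le Cr$. For fixed $u'$, this is an event of the form in Proposition 5.1. Thus
$$\lambda(xH^{(r)})\le Cr^{\alpha_0}/\nu^+[w].$$
In this case choose $n=\lfloor a_2\log T\rfloor$, with $a_2>0$ so small that $C/\nu^+[w]\le T^{a_1\varepsilon_1}$. Apply Lemma 7.1, taking $f$ to be the conditional expectation of the abelian phase given $g$. We get $\|\mathcal T_w\|^4\le T^{-a_1\varepsilon_1}$. ∎

### 7.3. Transfer operators and correlations

Let $\mathcal L$ be the normalized transfer operator of $\nu$ on a Hölder space over $\Sigma^+$. Set $\mathcal L_\rho h=\mathcal L(\rho(\mathbf c)^{-1}h)$. Unitarity gives the usual inequalities
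$$\|\mathcal L_\rho^mh\|_\infty\le\|h\|_\infty,\qquad|\mathcal L_\rho^mh|_{\rm Hol}\le C(1+T)\|h\|_\infty+Ce^{-cm}|h|_{\rm Hol}.\tag{7.2}$$

Let $T$ be large and put $\|h\|_T=\|h\|_\infty+T^{-2}|h|_{\rm Hol}$. Suppose $\|h\|_T\le1$ and $m\ge A\log T$, with $A$ a large constant. If $D(s,u)$ is the conditional density of the past given the future, then
$$\mathcal L_\rho^mh(u)=\int\rho(\mathbf c_m(s^mu))^{-1}h(s^mu)\,D(s,u)\,d\nu^-(s).$$
Take $n$ from Proposition 7.2 and a point $u_w$ in each cylinder of length $n$. By (2.2), for $u\in[w]$ this expression equals
$$\int\rho(K(s,u))h_w(s)\,d\nu^-(s)+O(T^2e^{-cm}+e^{-cn}),$$
where $h_w(s)=D(s,u_w)\rho(\mathbf c_m(s^m\bar u))^{-1}h(s^m\bar u)$ is bounded. Hence $\|\mathcal L_\rho^mh\|_{L^1}\le T^{-\gamma}$. The spectral gap of $\mathcal L$ now gives
$$|\mathcal L_\rho^{2m}h|\le\mathcal L^m|\mathcal L_\rho^mh|\le T^{-\gamma}+CT^2e^{-cm}.$$
Together with (7.2), and after decreasing $\gamma$, this proves
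$$\|\mathcal L_\rho^{2m}\|_T\le T^{-\gamma}.\tag{7.3}$$

Write $\rho(t,g)=e^{ibt}\tau(g)$ and allow $b$ to be complex. Fix $m$ comparable to $\log T$. On a unit disc about a real value of $b$, the holomorphic family $\mathcal L_{b,\tau}^{2m}$ has norm at most $T^C$, and it satisfies (7.3) on the real diameter. By the two-constants theorem, its norm is at most $T^{-\gamma/2}$ on a smaller disc whose radius is independent of $T$. Summing the Neumann series gives, in a fixed strip and for large $T$,
$$\|(1-\mathcal L_{b,\tau})^{-1}\|_{\rm Hol}\le C(1+|b|+\|d\tau\|)^C.\tag{7.4}$$

For bounded $T$ and real $b$, the operators are quasi-compact. Suppose $\mathcal L_\rho h=h\ne0$. The maximum principle shows that $|h|$ is constant and $h\circ\sigma=\rho(\mathbf c)^{-1}h$. By (2.2), $h(u)=\rho(K(s,u))h(\bar u)$. Proposition 3.1 then forces $\rho$ to be trivial. After narrowing the strip, the only singularity of the resolvent is therefore the usual simple pole at $b=0$, $\tau=1$.

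We recall the standard passage from (7.4) to correlations, as in [D1]. Let $f_1,f_2$ be $\tau$-equivariant functions of $C^1$ norm one, and fix a large time $t$. Choose a past $\bar s$ for each symbol. In the suspension, replace
$$f_j(\Phi_yX(s,u))\quad\text{by}\quad f_j(\Phi_{y+\varepsilon t}X(\bar s,u)).$$
By invariance and stable contraction, correlations change by $O(e^{-c\varepsilon t})$. The new observables depend only on $(u,y)$ and have Hölder norms $O(e^{C\varepsilon t})$.

Up to an entire term bounded in the strip, the Laplace transform of their correlation at $ib$ is a matrix coefficient of $\mathcal L_{b,\tau}(1-\mathcal L_{b,\tau})^{-1}$. Its pole accounts for the product of the means. Mollify in time at scale $e^{-\varepsilon t}$, which changes the original correlation by $O(e^{-\varepsilon t})$, and shift the contour using (7.4). The centred correlation is at most
$$C(1+\|d\tau\|)^C\big(e^{-c\varepsilon t}+e^{C\varepsilon t-\gamma t}\big).$$
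Choose $\varepsilon$ small. Summing over the Peter–Weyl decomposition gives exponential decay for $C^k$ observables, for some $k$. Mollification extends it to Hölder observables. Theorem A is proved. ∎

## 8. Applications

### Proof of Theorem C

When $G$ is trivial, a flat factor means exactly that $E^s\oplus E^u$ is $C^1$ and integrable. Theorem A gives one implication.

Conversely, in that case $\omega$ is a closed one-form equal to one on the generator. Given $\varepsilon>0$, Dirichlet's theorem provides an integer $1\le b\le C\varepsilon^{-b_1(\mathcal M)}$ and a closed form $\omega'=b\omega+O(\varepsilon)$ with integer periods. The function $f=\exp(2\pi i\int\omega')$ satisfies
$$\|f\|_{C^1}=O(b),\qquad f\circ\varphi_t=e^{2\pi ibt}f+O(\varepsilon t).$$
Taking $t=1/(2b)$ shows that $\int f\,d\mu=O(\varepsilon)$. At $t=\varepsilon^{-1/2}$, the correlation of $f$ and $\bar f$ has modulus tending to one, while their norms are polynomial in $t$. So the flow is not exponentially mixing. ∎

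In the integrable case, the level sets of $f$ are global cross-sections. If also $b_1(\mathcal M)\le1$, the periods of $\omega$ are discrete and the flow is not mixing. This justifies the cases of the Bowen–Ruelle conjecture stated in §1.

### Proof of Theorem B

Liouville measure is a Hölder equilibrium state, and ergodicity implies transitivity. Given [BG] and [ZZ], it remains to exclude flat factors.

If $\mathfrak i$ defines a flat factor, then $\omega$ modulo $\mathfrak i$ is $C^1$ and satisfies the Maurer–Cartan equation. We may enlarge $\mathfrak i$ so that $\mathfrak l/\mathfrak i$ is one-dimensional or simple.

**One-dimensional quotients.** Here $\omega_\ell$ is closed for some nonzero Ad-invariant $\ell$. If $\ell|_{\mathfrak g}=0$, it is a nonzero multiple of the contact form, which is not closed. Otherwise we are in dimension three or in the unitary case, and the circle bundle given by $SO(2)$ or by the determinant has zero real Chern class on $SM$.

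In dimension three this is false on a fibre $S^2$. In the unitary case the class is the pullback of $c_1(M)$. It is nonzero, because the Ricci curvature is negative and $H^2(M;\mathbb R)\to H^2(SM;\mathbb R)$ is injective.

**Simple quotients.** Here the bundle associated with a simple adjoint quotient of $G$ has a flat connection. It is therefore trivial over each fibre $S^{n-1}$.

For the real frame bundle with $n\ne5$, this makes $S^{n-1}$ parallelizable, so $n=4$ or $8$. For $n=5$, it is excluded by $p_1(\Lambda^\pm TS^4)\ne0$. For the unitary frame bundle in complex dimension $m\ge3$, the clutching class of $U(m)\to S^{2m-1}$ generates $\pi_{2m-2}(U(m-1))=\mathbb Z/(m-1)!$. It stays nonzero in $PU(m-1)$. This proves (1) and (3), and also (2) for $n\ne4,8$.

**Dimensions 4 and 8.** Suppose $-1\le\sec\le-\delta$ with $\delta>1/4$, and that there is a flat factor. Since $\pi_1(SM)=\pi_1(M)$, there is a flat Euclidean bundle $F\to M$ and a $C^1$ field of isometries $f(x,v):F_x\to v^\perp$ that is parallel along geodesics. Such a section is smooth [GL, Theorem 1.4] and has finite spherical harmonic degree [GPSU, Theorem 4.1].

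Let $U$ be its top harmonic component, of degree $k$. For complex null vectors $\zeta$, the top-degree equations are
$$(\nabla_\zeta U)(\zeta)=0,\qquad\zeta\cdot U(\zeta)=0.$$
For $w\cdot\zeta=0$ and $a\in F_x\otimes\mathbb C$, put $\phi=w\cdot U_x(\zeta)a$.

Suppose first that $\phi\not\equiv0$, and maximize $|\phi|/(|\zeta|^k|w||a|)$. At the maximum, write $\zeta=e_1+ie_2$ with $e_1,e_2$ orthonormal, and take $|w|=1$. Then $w\perp e_1,e_2$, since adding a multiple of $\zeta$ to $w$ does not change $\phi$. Put $R=R(e_1,e_2)$. Differentiating the first equation in the direction $\bar\zeta$ gives
$$(\nabla^2_{e_1,e_1}+\nabla^2_{e_2,e_2})\phi=i\,d_{\zeta,w}\phi(R\zeta,Rw).$$
Holomorphy and maximality in $(\zeta,w)$ give
$$d_{\zeta,w}\phi(R\zeta,Rw)/\phi=ik\sec(e_1,e_2)+\langle Rw,w\rangle.$$
By maximality in $x$, the real part of $(\nabla^2_{e_1,e_1}+\nabla^2_{e_2,e_2})\phi/\phi$ is nonpositive. Berger's curvature inequality [CLMS, Lemma 2.1] now yields
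$$k\delta\le|\langle Rw,w\rangle|\le\tfrac23(1-\delta).$$
Hence $k\le1$.

If instead $\phi\equiv0$, then $U(\zeta)a=h(\zeta,a)\zeta$ on the null cone. The same argument applied to $h$, without $w$, gives $(k-1)\delta\le0$.

Thus $f$ has degree at most one. It is linear in $v$, since it takes values in $v^\perp$. On the universal cover, a parallel unit section $a$ gives $f(x,v)a=J_xv$, where $J$ is an orthogonal almost complex structure with $(\nabla_vJ)v=0$. This is a nearly Kähler structure. As explained in [CLMS, §4.2], Nagy's structure theorem forces it to be Kähler in negative curvature, and Berger's theorem then contradicts $\delta>1/4$. ∎

## References

[BdS] Y. Benoist, N. de Saxcé, *A spectral gap theorem in simple Lie groups*, Invent. Math. 205 (2016); arXiv:1405.1808.

[BG] M. Brin, M. Gromov, *On the ergodicity of frame flows*, Invent. Math. 60 (1980).

[BKS] S. Baker, O. Khalil, T. Sahlsten, *Fourier decay from $L^2$-flattening*, arXiv:2407.16699.

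[Bo] R. Bowen, *Symbolic dynamics for hyperbolic flows*, Amer. J. Math. 95 (1973).

[BW] O. Butterley, K. War, *Open sets of exponentially mixing Anosov flows*, J. Eur. Math. Soc. 22 (2020).

[CL] M. Cekić, T. Lefeuvre, *Semiclassical analysis on principal bundles*, arXiv:2405.14846.

[CLMS] M. Cekić, T. Lefeuvre, A. Moroianu, U. Semmelmann, *On the ergodicity of the frame flow on even-dimensional manifolds*, arXiv:2111.14811.

[D1] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).

[D2] D. Dolgopyat, *On mixing properties of compact group extensions of hyperbolic systems*, Israel J. Math. 130 (2002).

[DJ] S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, Anal. PDE 11 (2018).

[EPZ] A. Eskin, R. Potrie, Z. Zhang, *Geometric properties of partially hyperbolic measures and applications to measure rigidity*, preprint (2023).

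[GL] Y. Guedes Bonthonneau, T. Lefeuvre, *Radial source estimates in Hölder–Zygmund spaces for hyperbolic dynamics*, Ann. H. Lebesgue 6 (2023).

[GPSU] C. Guillarmou, G. Paternain, M. Salo, G. Uhlmann, *The X-ray transform for connections in negative curvature*, Comm. Math. Phys. 343 (2016).

[HdS] W. He, N. de Saxcé, *Sum-product for real Lie groups*, J. Eur. Math. Soc. 23 (2021); arXiv:1806.06375.

[J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[Kh] O. Khalil, *Exponential mixing via additive combinatorics*, preprint (2023).

[Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).

[Mo] C. Moore, *Exponential decay of correlation coefficients for geodesic flows*, MSRI Publ. 6 (1987).

[Pl] J. Plante, *Anosov flows*, Amer. J. Math. 94 (1972).

[PZ] M. Pollicott, D. Zhang, *Rapid mixing for compact group extensions of hyperbolic flows*, arXiv:2405.07356.

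[Ra] M. Ratner, *Markov partitions for Anosov flows on $n$-dimensional manifolds*, Israel J. Math. 15 (1973).

[Si] S. Siddiqi, *Decay of correlations for certain isometric extensions of Anosov flows*, Ergodic Theory Dynam. Systems 43 (2023).

[St] L. Stoyanov, *Spectral properties of Ruelle transfer operators for regular Gibbs measures and decay of correlations for contact Anosov flows*, Mem. Amer. Math. Soc. 283 (2023).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).

[ZZ] H. Zhang, S. Zhang, *Pinching and tensorial rigidity for ergodicity of frame flows*, arXiv:2608.09600.
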